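# Quaternionic reduction and the exceptional Wolf spaces

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

**0.1.** Varieties are complex and reduced, representations are finite dimensional, and dimensions are complex unless called real. Let $V$ be a positive definite quaternionic Hermitian space. Let $K$ be a compact Lie group acting on $V$ by quaternionic linear isometries, with quadratic moment map $\mu:V\to\mathfrak k^*\otimes\mathbb R^3$. The hyperkähler quotient [HKLR] is
$$X=\mu^{-1}(0)/K. \tag{0.1}$$
By a *stratum* we mean a connected component of the set of points of a given orbit type in $X\setminus\{0\}$. Every stratum $S$ is a hyperkähler manifold [DS] on which the nonzero quaternions $\mathbb H^*$ act. The quaternionic Kähler orbifolds $S/\mathbb H^*$ are the quotients of quaternionic projective space in the sense of Galicki and Lawson [GL].

A quaternionic Kähler manifold will be called a *local quotient* if some nonempty open subset of it is isomorphic, up to scale, to an open subset of some $S/\mathbb H^*$. We do not ask that any of its symmetries lift to $V$.

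**Examples.**

[1] The spaces $\mathbb HP^n$, $Gr_2(\mathbb C^n)$ and $\widetilde{Gr}_4(\mathbb R^n)$ are quotients, with $K=1$, $U(1)$ and $Sp(1)$ respectively.

[2] The spaces $G_2/SO(4)$ and $F_4/Sp(3)Sp(1)$ are local quotients. They are branched covers, of degrees 3 and 2, of quotients of quaternionic projective spaces ([KS1], [KS3]).

**0.2.** The compact quaternionic Kähler symmetric spaces of positive scalar curvature, or Wolf spaces, correspond to the complex simple Lie algebras $\mathfrak g$ [Wo]. The examples account for all but three of them. Our main theorem decides those three.

**Theorem 0.1.** *The Wolf space of $\mathfrak g$ is a local quotient if and only if $\mathfrak g$ is not of type $E_6$, $E_7$ or $E_8$.*

Kronheimer [Kr] gave every nonzero nilpotent orbit $O\subset\mathfrak g$ a hyperkähler metric by an infinite dimensional construction. The group $\mathbb H^*$ acts on $O$, and $O/\mathbb H^*$ is quaternionic Kähler [Sw]. For the minimal orbit it is the Wolf space. We call $O$ a local quotient when $O/\mathbb H^*$ is one.

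**Theorem 0.2.** *Let $O\subset\mathfrak g$ be a nonzero nilpotent orbit other than the principal orbit of $G_2$. Then $O$ is a local quotient if and only if $\mathfrak g$ is classical, or $\mathfrak g$ is of type $G_2$, or $O$ is the minimal orbit of $F_4$.*

The principal orbit of $G_2$ is the one case that we have not been able to decide.

Theorem 0.1 is established in §2 and Theorem 0.2 in §3. We first show that a local isomorphism extends to a finite algebraic map. This transfers information from the Wolf space to the twistor space $S/\mathbb C^*$. In type $E$ it shows that $S/\mathbb C^*$ has at most one independent cycle class of codimension 2, and that its boundary has codimension at least 6. But when the boundary is this small, the Casimir form of $K$ and the square of the hyperplane class give two independent classes.

**Remark 0.3.** Theorem 0.1 has an equivalent form in which no metric appears. In type $E$ there is no finite graded Poisson morphism from the closure of the minimal orbit to the Hamiltonian reduction at $0$ of a symplectic representation of a reductive group. See Theorem 2.5.

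**0.3.** The positive halves of both theorems are known. Kraft and Procesi [KP] presented the classical nilpotent orbit closures as reductions of vector spaces, and Kobak and Swann [KS2] obtained the metrics in this way. The exceptional examples come from the shared orbits of Brylinski and Kostant [BK]; see also [BGP]. This is the state of knowledge recorded in [KS4, §2]. For $E_6$, Gaiotto, Neitzke and Tachikawa [GNT] later related a further reduction involving the minimal orbit to a linear quotient.

In the negative direction, it is a familiar observation that the centralizer of $K$ in $Sp(V)$ is a product of classical groups. Example [2] shows that this does not obstruct the local problem, since a quotient can have local Killing fields that do not come from $V$. Jia [Jia] has excluded a different kind of presentation, by cotangent bundles, in types $G_2$, $F_4$ and $E_8$. To our knowledge no Wolf space or nilpotent orbit was previously known not to be a local quotient.

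## 1. Hyperkähler quotients

**1.1.** A *cone* is a hyperkähler manifold $N$, with metric $\langle\ ,\ \rangle$ and complex structures $I_1,I_2,I_3$, together with a locally free action of $\mathbb H^*$ generated by vector fields $\zeta,I_1\zeta,I_2\zeta,I_3\zeta$, where $\nabla\zeta$ is the identity. Put
$$r=|\zeta|,\qquad \omega_a=\langle I_a\,\cdot\,,\cdot\rangle,\qquad \omega=\omega_2+i\omega_3 .$$
The word holomorphic refers to $I_1$, and degrees refer to the action of $\mathbb C^*\subset\mathbb H^*$. Thus $\omega$ is a holomorphic symplectic form of degree 2.

We use the following facts from [Sw]. A fixed multiple of $r^2$ is a Kähler potential. A unit quaternion $q$ acts isometrically, and it carries the complex structure defined by an imaginary unit $u$ to the one defined by $quq^{-1}$. The quotient $N/\mathbb H^*$ is quaternionic Kähler and determines $N$ locally.

Hence $N/\mathbb H^*$ is a local quotient exactly when an open subset of $N$ is isometric to an open subset of a stratum by a map preserving $I_1,I_2,I_3$ and $\zeta$. Such a map will be called a *local isomorphism*. Since a Ricci-flat Kähler metric is real analytic in holomorphic coordinates, so are $r$ and the action of $\mathbb H^*$.

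**1.2.** Let $K$ and $V$ be as in §0.1. Write $\dim V=2m$ and $\dim K_{\mathbb C}=l$, and put
$$Y=\{v\in V:\ \omega(xv,v)=0\ \text{ for all }x\in\mathfrak k_{\mathbb C}\}.$$
We recall two facts; see [DS] and [Ma, §1.2].

(1) The inclusion $\mu^{-1}(0)\subset Y$ induces a homeomorphism of $X$ with the affine variety $Y/\!/K_{\mathbb C}$. So $\mathbb C[X]$ is a positively graded Poisson algebra, and $r$ is a continuous proper function on $X$ vanishing only at $0$.

(2) There are finitely many strata. Each is a cone and a smooth locally closed subvariety, on which the Poisson bracket is that of $\omega$. The closure of a stratum consists of $0$ and a union of strata.

It follows that $\overline S\setminus S$ has codimension at least 2 in $\overline S$. It also follows that every irreducible closed Poisson subvariety of positive dimension is the closure of a stratum.

Let $\kappa:Y\to X$ be the quotient map. Call a stratum $S$ *free* if $K$ is connected and the stabilizers over $S$ are trivial. In that case Luna's slice theorem [Lu] shows that $S$ is open in $X$ and that $\kappa^{-1}(S)\to S$ is a principal $K_{\mathbb C}$-bundle. The moment map is a submersion along this bundle, so $\kappa^{-1}(S)$ is smooth and irreducible, and
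$$\dim\kappa^{-1}(S)=2m-l,\qquad \dim S=2m-2l. \tag{1.1}$$

**Lemma 1.1.** *Near each of its points, a stratum is locally isomorphic to a free stratum.*

**Proof.** Let $L$ be the stabilizer of a point $v\in\mu^{-1}(0)$. Then $V^L$ is a quaternionic subspace, and the restriction of $\mu$ to it is the moment map of $N_K(L)/L$. Near $v$ the stratum is the hyperkähler quotient of $V^L$ by this group, which acts freely there [DS]. Replacing the group by its identity component changes the quotient by a finite covering. QED

**1.3.** The next estimate is of a kind familiar for quivers; see [CB]. We include a proof for the generality needed here.

**Lemma 1.2.** *Assume that $K$ is connected. For every closed subvariety $Z\subset X$,*
$$\dim\kappa^{-1}(Z)\le m+\tfrac12\dim Z. \tag{1.2}$$

**Proof.** Let $W$ be an irreducible component of $\kappa^{-1}(Z)$, and let $\rho$ be the generic rank of $\omega$ on $W$. The radical of $\omega$ on a tangent space of $W$ lies in the symplectic complement of that space. Therefore $\dim W-\rho\le 2m-\dim W$, and it suffices to prove that $\rho\le\dim Z$.

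Differentiating the equations of $Y$ gives
$$\omega(xy,\eta)=0 \tag{1.3}$$
whenever $x\in\mathfrak k_{\mathbb C}$ and $\eta$ is tangent at $y$ to a curve in $Y$.

For a one parameter subgroup $\lambda$ of a fixed maximal torus of $K_{\mathbb C}$, let $V_{\ge0}$ be the sum of its nonnegative weight spaces. Let $p:V_{\ge0}\to V_0$ be the projection to weight zero. Since $\omega$ pairs opposite weights,
$$\omega|V_{\ge0}=p^*(\omega|V_0). \tag{1.4}$$
Let $W_\lambda$ be the set of $w\in W\cap V_{\ge0}$ for which $p(w)$ has a closed orbit. This set is constructible, because an orbit is closed exactly when it has least dimension in its fibre of $\kappa$.

By the Hilbert–Mumford theorem, $W$ is the union of the countably many sets $K_{\mathbb C}W_\lambda$. So for some $\lambda$ there is a smooth irreducible locally closed subvariety $T\subset W_\lambda$ such that $K_{\mathbb C}\times T\to W$ is dominant. By (1.3), the pullback of $\omega$ to $K_{\mathbb C}\times T$ comes from $T$. By (1.4), $\rho$ is then the generic rank of $\omega$ on a smooth dense subvariety $T_0$ of $p(T)\subset W$.

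All points of $T_0$ have closed orbits, so each fibre of $\kappa|T_0$ lies in a single orbit. At a general point the kernel of $d(\kappa|T_0)$ is therefore tangent to the orbit. By (1.3) it lies in the radical of $\omega|T_0$. Hence $\rho\le\dim\kappa(T_0)\le\dim Z$. QED

**1.4.** Write $A^i$ for the Chow group of cycles of codimension $i$. All Chow groups have rational coefficients. The following theorem says that the Kirwan map to the twistor space is injective in low degrees.

**Theorem 1.3.** *Let $S$ be a free stratum, and assume that $\dim(\overline S\setminus S)\le\dim S-2d$. Then for $i<d$ the dimension of $A^i(S/\mathbb C^*)$ is at least that of the space of invariant polynomials of degree at most $i$ on $\mathfrak k_{\mathbb C}$. In particular, if $K\ne1$ and $d\ge3$, then*
$$\dim A^2(S/\mathbb C^*)\ge2. \tag{1.5}$$

**Proof.** Let $\Gamma=K_{\mathbb C}\times\mathbb C^*$, where $\mathbb C^*$ acts on $V$ by scalars. We use the equivariant Chow groups $A^\Gamma_j$ of [EG], indexed by dimension. They vanish for $j$ above the dimension of the variety. They are modules over the ring $\Lambda=A^*_\Gamma(\mathrm{point})$, which is a rational form of the ring of invariant polynomials on $\mathfrak k_{\mathbb C}\oplus\mathbb C$. Thus $\Lambda$ is an integral domain, and $\Lambda^i$ has the dimension named in the theorem. The module $A^\Gamma_*(V)$ is free on $[V]$.

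Put $Y^\circ=\kappa^{-1}(S)$, let $Y_1$ be its closure, and let $D=Y_1\setminus Y^\circ$. In $A_*^\Gamma(V)$ write $[Y_1]=c\,[V]$ with $c\in\Lambda$. The restriction of $c$ to $\mathbb C^*$ is the degree of the projective variety $\mathbb P(Y_1)$ times a power of the generator, so $c\ne0$. Pushing forward to $V$, we conclude that
$$\Lambda^i\to A^\Gamma_{\dim Y_1-i}(Y_1),\qquad a\mapsto a\,[Y_1], \tag{1.6}$$
is injective.

Since $D\subset\kappa^{-1}(\overline S\setminus S)$, (1.1) and (1.2) give
$$\dim D\le m+(m-l-d)=\dim Y_1-d .$$
For $i<d$ the group $A^\Gamma_{\dim Y_1-i}(D)$ therefore vanishes. By the localization sequence, (1.6) remains injective after restriction to $Y^\circ$.

The group $\Gamma$ acts properly on $Y^\circ$ with quotient $S/\mathbb C^*$. For a proper action the rational equivariant Chow groups are those of the quotient [EG, Theorem 3]. So $\Lambda^i$ embeds in $A^i(S/\mathbb C^*)$.

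If $K\neq 1$, the constant 1 and a Casimir form, that is, a nondegenerate invariant quadratic form on $\mathfrak k_{\mathbb C}$, are linearly independent. This gives (1.5). QED

**Remark 1.4.** The range $i<d$ cannot be enlarged. For $U(1)$ acting diagonally on $\mathbb H^n$, $n\geq 2$, one has $d=n-1$, and $S/\mathbb C^*$ is the variety of incident points and hyperplanes in $\mathbb P^{n-1}$. Its group $A^{n-1}$ has dimension $n-1$, whereas $\Lambda^{n-1}$ has dimension $n$.

## 2. The minimal orbit and the main theorem

**2.1.** In this section $\mathfrak g$ is exceptional. Let $G$ be the corresponding simply connected group, and let $G_c$ be a compact form with Lie algebra $\mathfrak g_c$. Identify $\mathfrak g$ with its dual by the Killing form $(\ ,\ )$.

By [Kr] and [Sw], a nonzero nilpotent orbit $O$ is a cone with the following properties. The complex structure $I_1$ is the natural one, $\omega$ is the Kirillov–Kostant–Souriau form, $t\in\mathbb C^*$ acts as multiplication by $t^2$, and $G_c$ acts by automorphisms. The group $\mathbb H^*/\{\pm1\}$ acts freely, and $\mathbb P(O)$ is the twistor space of $O/\mathbb H^*$. The fibres of $\mathbb P(O)\to O/\mathbb H^*$, called twistor lines, are rational curves whose normal bundles are sums of copies of $\mathcal O(1)$ [Sa].

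Let $\widetilde O$ be the universal cover of $O$, and put $\widehat O=\operatorname{Spec}\mathbb C[\widetilde O]$. The ring $\mathbb C[\widetilde O]$ is a positively graded Poisson algebra, and the natural map $\varepsilon:\widehat O\to\overline O$ is finite [BK]. The minimal orbit is simply connected and homogeneous under $G_c\times\mathbb R_+$, and for it $\widehat O=\overline O=O\cup\{0\}$.

**Proposition 2.1.** *Let $\varphi$ be a local isomorphism from $O$ to a stratum $S\subset X$. After its domain is shrunk and lifted to $\widetilde O$, the map $\varphi$ extends to a $\mathbb C^*$-equivariant Poisson morphism*
$$\pi:\widehat O\to X \tag{2.1}$$
*whose image is dense in $\overline S$.*

**Proof.** Choose a point $e$ in the domain of $\varphi$ and a small ball $U_0$ through $e$ complementary to the $\mathbb H^*$-orbits. Put $U=\mathbb H^*\times U_0$ and $o=(1,e)$. Define maps $\alpha:U\to O$ and $\beta:U\to S$ by
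$$\alpha(q,u)=qu,\qquad \beta(q,u)=q\,\varphi(u).$$
They induce the same cone structure near $1\times U_0$, and hence, by equivariance, on all of $U$.

Let $F_k$ be the space of holomorphic functions of degree $k$ on $U$. Its elements are the sections of a line bundle on $U/\mathbb C^*$, which is a connected neighbourhood of a twistor line. The bundle restricts to $\mathcal O(k)$ on that line. A section vanishing to order exactly $s$ along the line has a nonzero leading term in a sum of copies of $H^0(\mathbb P^1,\mathcal O(k-s))$, so $s\le k$. Consequently $F_k$ is finite dimensional.

The vector fields of $\mathfrak g$ pull back by $\alpha$ to $U$ and commute with $\mathbb C^*$. They make $F_k$ a $\mathfrak g$-module, and therefore an algebraic $G$-module. For $f\in F_k$ put
$$\hat f(g)=(g^{-1}f)(o).$$
This is a regular function on $G$. It is right invariant under the identity component $G_e^0$ of the stabilizer of $e$, because the corresponding vector fields vanish at $o$. So it is a regular function on $G/G_e^0=\widetilde O$. By Taylor's formula it agrees near the base point with $f\circ\alpha^{-1}$.

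Apply this to $f=a\circ\beta$ for homogeneous $a\in\mathbb C[X]$. We find that the germ of $a\circ\varphi$ extends to an element of $\mathbb C[\widetilde O]$. Identities between regular functions can be checked on germs, so the resulting map $\mathbb C[X]\to\mathbb C[\widetilde O]$ is a graded Poisson homomorphism. Its kernel is the ideal of $\overline S$. QED

**2.2.** For the rest of §2, $O$ is the minimal orbit.

**Proposition 2.2.** *The morphism $\pi:\overline O\to X$ of (2.1) is finite and commutes with $\mathbb H^*$.*

**Proof.** The set $\Omega=\pi^{-1}(S)$ is a nonempty Zariski open subset of $O$, so it is connected and dense. Fix $q\in\mathbb H^*$. The identities
$$r\circ\pi=r,\qquad \pi\circ q=q\circ\pi \tag{2.2}$$
hold on the open set $\alpha(U)$, since $\pi\circ\alpha=\beta$. They hold on $\Omega$ by real analyticity, and on $\overline O$ by continuity. The first gives $\pi^{-1}(0)=\{0\}$, which implies finiteness because $\pi$ is graded. QED

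**2.3.** The next lemma can also be read from Tasaki's classification of quaternionic submanifolds [Ta].

**Lemma 2.3.** *If $\mathfrak g$ is of type $E$, every proper closed subvariety $B\subset O$ that is stable under $\mathbb H^*$ has codimension at least 6.*

**Proof.** Since $B$ is stable under unit quaternions, it is complex analytic for $I_2$ as well as for $I_1$. On a dense open subset of $B$ it is a complex submanifold for both. There its image in the Wolf space is a quaternionic submanifold, and such submanifolds are totally geodesic [Gr]. By homogeneity we may suppose that a given one passes through the base point.

Let $\mathfrak s\cong\mathfrak{sl}_2$ belong to the highest root, and let $\mathfrak g=\bigoplus_{|j|\le2}\mathfrak g_j$ be the grading it defines. Then $\dim\mathfrak g_2=1$. The complexified tangent space of the Wolf space is $\mathfrak p=\mathfrak g_1\oplus\mathfrak g_{-1}$, and its quaternionic structure comes from $\mathfrak s$. If $h^\vee$ denotes the dual Coxeter number, then
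$$\dim\mathfrak p=4\,(h^\vee(\mathfrak g)-2). \tag{2.3}$$

The complexified tangent space of our submanifold is an $\mathfrak s$-stable Lie triple system $\mathfrak p'\subsetneq\mathfrak p$. The subalgebra $\mathfrak s+[\mathfrak p',\mathfrak p']+\mathfrak p'$ is the complexification of a subalgebra of $\mathfrak g_c$, so it is reductive. Its ideals are graded, so one simple ideal $\mathfrak g'$ contains $\mathfrak g_2$. This ideal contains $\mathfrak s$, and hence also $\mathfrak p'=[\mathfrak s,\mathfrak p']$. Its top graded piece is one dimensional, so $\mathfrak s$ belongs to a highest root of $\mathfrak g'$ as well. Applying (2.3) to $\mathfrak g'$, we see that the codimension of $B$ at the point considered is
$$2\,\big(h^\vee(\mathfrak g)-h^\vee(\mathfrak g')\big). \tag{2.4}$$

Here $\mathfrak g'$ is a proper simple subalgebra, so its rank is at most that of $\mathfrak g$. For $E_8$ this gives $h^\vee(\mathfrak g')\le18$, against $h^\vee(\mathfrak g)=30$. For $E_7$ it gives $h^\vee(\mathfrak g')\le13$, against 18. For $E_6$ it gives $h^\vee(\mathfrak g')\le9$, against 12, unless $\mathfrak g'$ is of type $B_6$ or $D_6$.

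Now $B_6$ has the same dimension as $E_6$. A subalgebra $D_6$ would contain a Cartan subalgebra of $E_6$, and the 12 remaining roots would be the weights of its vector representation. These are shorter than the roots of $D_6$, whereas $E_6$ is simply laced. So neither case occurs, and (2.4) is at least 6. QED

**2.4.** There is a converse to Propositions 2.1 and 2.2. Its proof adapts Salamon's description of Killing fields on the twistor space [Sa].

**Proposition 2.4.** *If there is a finite $\mathbb C^*$-equivariant Poisson morphism $\pi:\overline O\to X$, then $O$ is a local quotient.*

**Proof.** The image of $\pi$ is an irreducible closed Poisson subvariety. It is therefore the closure of a stratum $S$ with $\dim S=\dim O$. Let $\Omega=\pi^{-1}(S)$. Its complement in $O$ has codimension at least 2.

A Poisson map between symplectic manifolds of equal dimension is étale, so $\Omega\to S$ is a finite covering. Since $\mathbb H^*$ is simply connected, the cone structure of $S$ lifts to $\Omega$. The lifted structure has the usual $I_1$, $\omega$ and $\mathbb C^*$-action. We show that it is the standard one, up to an automorphism of $\mathfrak g$. Until the last paragraph, $r$ and the action of $\mathbb H^*$ refer to the lifted structure.

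By the theorems of Hartogs and Borel–Weil, the holomorphic functions of degree 2 on $\Omega$ are the linear ones. Under the Poisson bracket they form a copy of $\mathfrak g$. The quaternion $j$ acts antiholomorphically and $j^*\omega=\bar\omega$. Hence the functions satisfying
$$f\circ j=\bar f \tag{2.5}$$
form a real form $\mathfrak g_{\mathbb R}$ of $\mathfrak g$.

Take such an $f$ and a point $p\in\Omega$. The function $f((a+bj)p)$ is holomorphic of degree 2 in $(a,b)\in\mathbb C^2\setminus\{0\}$, so it equals $c_0a^2+c_1ab+c_2b^2$. Since $j(a+bj)=-\bar b+\bar aj$, condition (2.5) forces $c_1$ to be imaginary. If $\xi$ is the real vector field with $\omega(\xi,\cdot)=df$, then at $p$
$$\langle\xi,\zeta\rangle=\omega_2(\xi,I_2\zeta)=\operatorname{Re}df(I_2\zeta)=\operatorname{Re}c_1=0 .$$
As $\zeta$ is the gradient of $r^2/2$, the algebra $\mathfrak g_{\mathbb R}$ annihilates $r$ on $\Omega$.

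The function $r$ is continuous and proper on $\overline O$. A one parameter orbit that starts in $\Omega$ leaves it only at a discrete set of times. So the adjoint group of $\mathfrak g_{\mathbb R}$ preserves $r$ on $\overline O$. It thus preserves the compact set $\{r=1\}$, which spans $\mathfrak g$, and so $\mathfrak g_{\mathbb R}$ is compact. After an automorphism we may assume that $\mathfrak g_{\mathbb R}=\mathfrak g_c$.

Since $G_c\times\mathbb R_+$ is transitive on $O$, the lifted and the standard functions $r$ are proportional. Hence so are the two metrics. Their volume forms are both determined by $\omega$, so the metrics are equal. The metric and $\omega$ determine $I_2$ and $I_3$, so the two cone structures agree. QED

Together with Example [1], the next result proves Theorem 0.1.

**Theorem 2.5.** *Let $O$ be the minimal orbit of an exceptional simple Lie algebra $\mathfrak g$. The following are equivalent.*

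*(a) $O$ is a local quotient.*

*(b) For some $K$ and $V$ there is a finite $\mathbb C^*$-equivariant Poisson morphism $\overline O\to X$.*

*(c) $\mathfrak g$ is of type $G_2$ or $F_4$.*

**Proof.** Propositions 2.1, 2.2 and 2.4 show that (a) and (b) are equivalent.

Assume (c). By [BK], the orthogonal projections from $G_2$ to $\mathfrak{sl}_3$ and from $F_4$ to $\mathfrak{so}_9$ map $\overline O$ finitely onto the closures of the orbits of Jordan types $(3)$ and $(2^4,1)$. These maps are graded and, when suitably scaled, Poisson. Both targets are of the form $X$ by [KP] and [KS2]. This gives (b).

It remains to show that (a) fails in type $E$. Suppose that it holds. By Lemma 1.1 there is a local isomorphism from $O$ to a free stratum $S$. By Propositions 2.1 and 2.2 it extends to a finite surjection $\pi:\overline O\to\overline S$ commuting with $\mathbb H^*$. Put $\Omega=\pi^{-1}(S)$. Lemma 2.3 applies to $B=O\setminus\Omega$. Since $\overline S\setminus S=\pi(B)\cup\{0\}$, we get
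$$\dim(\overline S\setminus S)\le\dim S-6. \tag{2.6}$$

The variety $\mathbb P(O)$ is $G/P$, where $P$ is the maximal parabolic subgroup attached to the one simple root not orthogonal to the highest root. Its Schubert varieties of codimension 2 correspond to the neighbours of that root in the Dynkin diagram. In each of the types $E_6,E_7,E_8$ this root is an end node, so $A^2(\mathbb P(O))$ is one dimensional.

Restriction to an open set is surjective on Chow groups. With rational coefficients, so is direct image under a finite surjection. Thus we have surjections
$$A^2(\mathbb P(O))\to A^2(\Omega/\mathbb C^*)\to A^2(S/\mathbb C^*),$$
and $\dim A^2(S/\mathbb C^*)\le1$. In view of (2.6), Theorem 1.3 forces $K=1$.

But then $\overline S=V$, and a nonzero linear function on $V$ pulls back to a nonzero function of degree 1 on $O$. This is impossible, since $-1\in\mathbb C^*$ acts trivially on $O$. QED

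**Remark 2.6.** The group $A^2(\mathbb P(O))$ is also one dimensional for $G_2$ and $F_4$. What fails there is Lemma 2.3. The subalgebras $\mathfrak{sl}_3$ and $\mathfrak{so}_9$ give the values 2 and 4 in (2.4), and the corresponding submanifolds are fixed by the covering groups in Example [2].

## 3. The other nilpotent orbits

**3.1.** Now let $O$ be any nonzero nilpotent orbit of an exceptional simple Lie algebra. We reduce to Theorem 2.5 in two steps.

**Proposition 3.1.** *The morphism $\pi:\widehat O\to X$ of (2.1) is finite.*

**Proof.** For $x\in\mathfrak g_c$ let $\xi_x$ be the corresponding Killing field on $O$. The inclusion $O\subset\mathfrak g$ is a moment map of degree 2. So there is a constant $c$ such that
$$(x,e)=c\,\omega_e(\xi_x,\zeta)\qquad(e\in O). \tag{3.1}$$
Transport the fields $\xi_x$ to an open subset of $S$ by $\varphi$. By Nomizu's theorem [No], a Killing field on a connected open subset of a simply connected analytic Riemannian manifold extends to the whole manifold. The $\xi_x$ therefore extend to the universal cover $\widetilde S$.

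The right side of (3.1) now defines a real analytic map $\Phi:\widetilde S\to\mathfrak g$, which equals $\varphi^{-1}$ on an open set. Hence $\Phi$ is holomorphic and $\zeta\Phi=2\Phi$.

Regard $\Phi$ as a multivalued function on $S$. By analytic continuation, its graph lies in the Zariski closure of the image of $(\pi,\varepsilon):\widehat O\to X\times\mathfrak g$. This closure has the same dimension as $S$, so $\Phi$ has only finitely many branches.

For a linear form $\ell$ on $\mathfrak g$, the elementary symmetric functions of the branches of $\ell\circ\Phi$ are holomorphic on $S$. Since $\overline S\setminus S$ has codimension at least 2, they extend to the normalization of $\overline S$. They are therefore bounded where $r\le1$. By homogeneity, all branches satisfy $|\Phi|\le Cr^2$ for some constant $C$.

The set $\widetilde O\cap\pi^{-1}(S)$ is connected, and on it $\varepsilon$ is a branch of $\Phi\circ\pi$, again by continuation. Hence $|\varepsilon|\le C\,r^2\circ\pi$ on this set, and by continuity on all of $\widehat O$. So $\pi^{-1}(0)$ is contained in the finite set $\varepsilon^{-1}(0)$. As $\pi$ is graded, it is finite. QED

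**3.2.** Let $O'$ be the minimal orbit if $\mathfrak g$ is of type $E$, and the orbit of dimension 22 if $\mathfrak g$ is of type $F_4$. In type $F_4$ it lies in the closure of every nonzero orbit other than the minimal one [CM]. In all four cases $\widehat{O'}$ is, as a graded Poisson variety, the closure of a minimal orbit of type $E$. For $F_4$ this is the orbit shared with $E_6$ [BK].

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $e\in O'$, and let $\mathfrak c$ be its centralizer. As a $\mathfrak c$-module, $\mathfrak g^f=\mathfrak c\oplus M\oplus\mathbb C$, where $M$ is a sum of minuscule modules of the following dimensions.

| $\mathfrak g$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ |
|---|---|---|---|---|
| $\mathfrak c$ | $A_5$ | $D_6$ | $E_7$ | $A_3$ |
| $M$ | $20$ | $32$ | $56$ | $4+4+6$ |

Each nonzero weight of $\mathfrak c$ on $\mathfrak g^f$ takes the value 1 on some coroot. So none of these weights is $k$ times an integral weight with $k\ge2$.

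A $G$-orbit closure in $\widehat O$ need not be a Poisson subvariety, and this is the reason for the next lemma.

**Lemma 3.2.** *Assume that $O'\subset\overline O$, and let $y\in\widehat O$ lie over $e$. Then the closure of $Gy$ is a Poisson subvariety of $\widehat O$.*

**Proof.** The action of $G$ on $\widehat O$ is Hamiltonian and has finitely many orbits, so there are finitely many symplectic leaves. These are then smooth locally closed subvarieties whose closures are Poisson [BG, §3.7]. Let $\mathcal L$ be the leaf through $y$. It contains $Gy$ as a symplectic submanifold. It suffices to show that the normal space $N$ to $Gy$ in $\mathcal L$ at $y$ is zero.

Let $C\subset G$ be the connected subgroup with Lie algebra $\mathfrak c$. Let $\mathbb C^*$ act by the product of the grading action with $t^{-h}\in G$. The group $\mathbb C^*\times C$ fixes $e$. Being connected, it also fixes $y$, since $\varepsilon^{-1}(e)$ is finite. It preserves the Slodowy slice $e+\mathfrak g^f$, and the weights of $\mathbb C^*$ on $\mathfrak g^f$ are at least 2.

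The slice is transverse to $O'$. So near $y$ its preimage in $\mathcal L$ is a manifold with tangent space isomorphic to $N$. Linearizing the action of a maximal compact subgroup of $\mathbb C^*\times C$ on this manifold, we obtain from $\varepsilon-e$ an equivariant holomorphic germ
$$\psi:(N,0)\to(\mathfrak g^f,0)$$
with finite fibres.

Take a weight vector in $N$, of weight $a$ for $\mathbb C^*$ and $\lambda$ for $C$. The restriction of $\psi$ to the line it spans is nonconstant. It therefore has a nonzero Taylor coefficient of some order $k\ge1$, and this is a vector of weight $(ka,k\lambda)$ in $\mathfrak g^f$. Thus $a>0$.

The space $N$ carries a symplectic form of weight 2, so $2-a$ is also a weight and is also positive. Hence $a=1$ and $k\ge2$. The observation preceding the lemma now gives $\lambda=0$.

So $C$ acts trivially on $N$, and $\psi$ takes values in the line of $C$-fixed vectors of $\mathfrak g^f$. Then $\dim N\le1$. Since $N$ is symplectic, $N=0$. QED

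**Theorem 3.3.** *No nonzero nilpotent orbit of type $E_6$, $E_7$ or $E_8$ is a local quotient. In type $F_4$ only the minimal orbit is a local quotient.*

**Proof.** Let $O$ be one of the orbits to be excluded, so that $O'\subset\overline O$. Suppose that $O$ is a local quotient. Propositions 2.1 and 3.1 give a finite graded Poisson morphism $\pi:\widehat O\to X$.

Let $y$ be as in Lemma 3.2, and let $Z$ be the closure of $Gy$. The universal cover of $O'$ covers $Gy$, compatibly with the symplectic forms and the $\mathbb C^*$-actions. This gives a graded Poisson morphism $\widehat{O'}\to Z$, which is finite because $\widehat{O'}$ is finite over $\overline{O'}$. By Lemma 3.2 the composite
$$\widehat{O'}\to Z\subset\widehat O\to X$$
is Poisson. It is thus a morphism as in Theorem 2.5(b) for a minimal orbit of type $E$, which is a contradiction. QED

**3.3.** To finish the proof of Theorem 0.2 we recall why the remaining orbits are local quotients. By [KS4, Proposition 2.2], a nilpotent orbit has only one $G_c$-invariant cone structure in which $I_1$ and $\omega$ are the natural ones and $j$ acts by the conjugation defining $\mathfrak g_c$. So the quotient metrics constructed on the classical orbits in [KS2] are Kronheimer's.

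The minimal orbits of $G_2$ and $F_4$ are covered by Theorem 2.5. The orbits of $G_2$ of dimensions 8 and 10 are, respectively, an open subset of the minimal orbit of $\mathfrak{so}_7$ and the quotient by $S_3$ of an open subset of the minimal orbit of $\mathfrak{so}_8$ [BK]. By the same uniqueness statement these identifications respect the cone structures, so both orbits are local quotients. With Theorem 3.3, this proves Theorem 0.2.

## References

[BG] K. Brown and I. Gordon, Poisson orders, symplectic reflection algebras and representation theory, *J. Reine Angew. Math.* **559** (2003), 193–216.

[BGP] C. Boyer, K. Galicki and P. Piccinni, 3-Sasakian geometry, nilpotent orbits, and exceptional quotients, arXiv:math/0007184.

[BK] R. Brylinski and B. Kostant, Nilpotent orbits, normality, and Hamiltonian group actions, *J. Amer. Math. Soc.* **7** (1994), 269–298.

[CB] W. Crawley-Boevey, Normality of Marsden–Weinstein reductions for representations of quivers, *Math. Ann.* **325** (2003), 55–79.

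[CM] D. Collingwood and W. McGovern, *Nilpotent Orbits in Semisimple Lie Algebras*, Van Nostrand Reinhold, 1993.

[DS] A. Dancer and A. Swann, The geometry of singular quaternionic Kähler quotients, *Internat. J. Math.* **8** (1997), 595–610.

[EG] D. Edidin and W. Graham, Equivariant intersection theory, *Invent. Math.* **131** (1998), 595–634.

[GL] K. Galicki and H. B. Lawson, Quaternionic reduction and quaternionic orbifolds, *Math. Ann.* **282** (1988), 1–21.

[GNT] D. Gaiotto, A. Neitzke and Y. Tachikawa, Argyres–Seiberg duality and the Higgs branch, arXiv:0810.4541.

[Gr] A. Gray, A note on manifolds whose holonomy group is a subgroup of $Sp(n)\cdot Sp(1)$, *Michigan Math. J.* **16** (1969), 125–128.

[HKLR] N. Hitchin, A. Karlhede, U. Lindström and M. Roček, Hyperkähler metrics and supersymmetry, *Comm. Math. Phys.* **108** (1987), 535–589.

[Jia] B. Jia, Cotangent models of nilpotent orbit closures, arXiv:2608.17206.

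[KP] H. Kraft and C. Procesi, Closures of conjugacy classes of matrices are normal, *Invent. Math.* **53** (1979), 227–247; On the geometry of conjugacy classes in classical groups, *Comment. Math. Helv.* **57** (1982), 539–602.

[Kr] P. Kronheimer, Instantons and the geometry of the nilpotent variety, *J. Differential Geom.* **32** (1990), 473–490.

[KS1] P. Kobak and A. Swann, Quaternionic geometry of a nilpotent variety, *Math. Ann.* **297** (1993), 747–764.

[KS2] P. Kobak and A. Swann, Classical nilpotent orbits as hyperKähler quotients, *Internat. J. Math.* **7** (1996), 193–210.

[KS3] P. Kobak and A. Swann, Exceptional hyperKähler reductions, *Twistor Newsletter* **44** (1998), 23–26.

[KS4] P. Kobak and A. Swann, HyperKähler potentials via finite-dimensional quotients, arXiv:math/0001027.

[Lu] D. Luna, Slices étales, *Mém. Soc. Math. France* **33** (1973), 81–105.

[Ma] M. Mayrand, Stratification of singular hyperkähler quotients, arXiv:1807.05992.

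[No] K. Nomizu, On local and global existence of Killing vector fields, *Ann. of Math.* **72** (1960), 105–120.

[Sa] S. Salamon, Quaternionic Kähler manifolds, *Invent. Math.* **67** (1982), 143–171.

[Sw] A. Swann, HyperKähler and quaternionic Kähler geometry, *Math. Ann.* **289** (1991), 421–450.

[Ta] H. Tasaki, Quaternionic submanifolds in quaternionic symmetric spaces, *Tôhoku Math. J.* **38** (1986), 513–538.

[Wo] J. Wolf, Complex homogeneous contact manifolds and quaternionic symmetric spaces, *J. Math. Mech.* **14** (1965), 1033–1047.
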